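\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cs}[2]{\left(\frac{#1}{#2}\right)}
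\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\begin{document}

\title[Special values of the cubic theta function]{Special values of the cubic theta function and square roots of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waldspurger proved that suitable square roots of the central $L$-values of the quadratic twists of a newform are the coefficients of a modular form. We treat the corresponding problem for the twists by pure cubic fields. For newforms of weight $2$ and level $N\equiv 2 \pmod 3$ we single out square roots of these central values and show that they are coefficients of a Dirichlet series with meromorphic continuation and a functional equation. Their smoothed sums satisfy an asymptotic formula with exponent $4/3$, whose constant is a twisted trace of special values of the cubic theta function on hyperbolic $3$-space. As an application, one non-vanishing twist implies infinitely many. We also show that certain twisted traces of the cubic theta function are explicit rational numbers.
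\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of Waldspurger \cite{wal81} and of Kohnen and Zagier \cite{kz}, the central $L$-values of the quadratic twists of a newform $f$ are essentially the squares of the Fourier coefficients of a modular form of half-integral weight. In particular, these values have distinguished square roots, and the Dirichlet series formed from the square roots has an analytic continuation and a functional equation. This is the source of many results on cancellation and non-vanishing in quadratic twist families.

For cubic twists, the theory of metaplectic forms gives generating series for the $L$-values themselves. Lieman \cite{lieman} treated the curves $x^3+y^3=d$, and Brubaker, Friedberg, and Hoffstein \cite{bfh} treated the twists of a $\mathrm{GL}_2$ form by cubic Hecke characters of a field containing the cube roots of unity. There are also formulas for individual square roots, due to Gross \cite{gross87} and, for $x^3+y^3=p$, to Rodriguez Villegas and Zagier \cite{rvz}. However, to our knowledge it has remained open whether the square roots in a cubic twist family of a general newform fit into any generating series with good analytic properties.

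Here we construct such a series for the twists by the pure cubic fields $\Q(\sqrt[3]{d})$. Put $\omega=e^{2\pi i/3}$, $\lambda=\sqrt{-3}$, $K=\Q(\omega)$, and $\OO=\Z[\omega]$. For $d\in\N$ let $\chi_d$ be the Kummer character of $K(\sqrt[3]{d})/K$, and let $L(f,\chi_d,s)$ be the $L$-function of $f$ over $K$ twisted by $\chi_d$. If $f$ belongs to an elliptic curve $E/\Q$ and $d$ is not a cube, then
\[
L(E/\Q(\sqrt[3]{d}),s)=L(E,s)\,L(f,\chi_d,s).
\]
This is a thin part of the family in \cite{bfh}, where $d$ runs over $\OO$. We assume that $f\in S_2(\Gamma_0(N))$ is a newform of level $N\equiv 2\pmod 3$. For levels prime to $3$, this congruence says that $L(f,\chi_d,s)$ has root number $+1$ when $d$ is prime to $N$.

We first define the square roots. Fix a cube $m=Nk^2$ with $k\mid N$, for instance $m=N^3$. Inside Hamilton's quaternions $\C+\C j$ we put
\begin{equation}\label{eq order}
J=\sqrt{m}\,j,\qquad B=K+KJ,\qquad R=\OO+\OO\lambda^{-1}(k+J/k).
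\end{equation}
Then $R$ is an order of reduced discriminant $N$ in the definite quaternion algebra $B$. Up to scaling, there is a unique function $\phi_f$ on the classes of locally principal left $R$-ideals which has the same Hecke eigenvalues as $f$. For $c\in\N$ prime to $3N$ we set
\begin{equation}\label{eq t intro}
t_f(c)=\sum_{\substack{b\in\OO/c\OO\\ |b|^2\equiv -m \ (c)}}\cs{b}{c}\phi_f\big(Rc+R(b+J)\big),
\end{equation}
where $\cs{b}{c}$ is the cubic residue symbol. The formula of Gross shows that
\begin{equation}\label{eq gross}
|t_f(c)|^2=C_f\cdot c\cdot L(f,\chi_c,1)
\end{equation}
if $c$ is also squarefree and $c\equiv\pm1\pmod 9$, with a constant $C_f>0$ independent of $c$. In Section~\ref{section L values} we prove \eqref{eq gross} and define $t_f(c)$ for all $c\in\N$.

Our result involves the cubic theta function $\theta$ of Kubota \cite{kubota69} and Patterson \cite{patterson}. It is a function on the hyperbolic space $\HH^3=\{z+rj: z\in\C,\ r>0\}$ which transforms with a cubic character under
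\[
\Gamma=\SL_2(\oo),\qquad \oo=\Z+3\OO.
\]
We scale it so that its constant term is $r^{2/3}$. For a cube $m$ prime to $3$ we consider the set
\[
\QQ_m=\left\{X=\begin{pmatrix}a&b\\ \overline b&c\end{pmatrix}: a,c\in\N,\ b\in\oo,\ \det(X)=m,\ X \text{ primitive}\right\},
\]
where primitive means that no rational prime divides $a,b$, and $c$ in $\OO$. The group $\Gamma$ acts on $\QQ_m$ by $g.X=gX\overline g^t$ with finitely many orbits, and the \emph{special point} $P_X=(b+J)/c\in\HH^3$ satisfies $P_{g.X}=gP_X$. We will construct a function $\psi$ on $\QQ_m$ which equals $\cs{b}{c}$ whenever $c$ is prime to $3m$, and for which $\psi(X)\theta(P_X)$ is $\Gamma$-invariant. For a $\Gamma$-invariant function $\phi$ on $\QQ_m$ we then have the \emph{twisted trace}
\[
\tr_{m,\phi}(\theta)=\sum_{X\in\Gamma\backslash\QQ_m}\frac{\phi(X)\psi(X)}{|\Gamma_X|}\,\theta(P_X),
\]
with $\Gamma_X$ the stabilizer of $X$ in $\Gamma/\{\pm1\}$. We regard $\phi_f$ as such a function by putting $\phi_f(X)=\phi_f(R+RP_X)$. Finally, we write $\xi(s)=(\sqrt3/2\pi)^s\Gamma(s)\zeta_K(s)$, and we let $\eta=\left(\frac{-3}{\cdot}\right)$ be the quadratic character of $K$.

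\begin{theorem}\label{main theorem}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$, with $N\equiv2\pmod 3$.
\begin{enumerate}
\item The function
\[
Z_f^*(s)=m^{s/2}\,\xi(3s-2)\sum_{c\geq1}t_f(c)c^{-s}\qquad(\Re(s)>2)
\]
extends to $\C$, with at most simple poles at $s=4/3$ and $s=2/3$ and no other poles, and $Z_f^*(s)=Z_f^*(2-s)$.
\item For $W\in C_c^\infty(0,\infty)$ and $\eps>0$ we have, as $x\to\infty$,
\[
\sum_{c\geq1}t_f(c)W(c/x)=\frac{4\,\tr_{m,\phi_f}(\theta)}{9\,m^{2/3}L(\eta,2)}\left(\int_0^\infty W(y)y^{1/3}dy\right)x^{4/3}+O(x^{1+\eps}).
\]
\item For every sufficiently large prime $n\equiv 2\pmod 3$ there is a newform $f$ of level $n$ or $n^3$ with $\tr_{n^3,\phi_f}(\theta)\neq0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The trivial bound for the sum in (2) is $x^{2+\eps}$. The Lindel\"of hypothesis, applied term by term, would give the exponent $3/2$, and the exponent $1$ in the error term corresponds to square-root cancellation. Thus the square roots have a bias of relative size $c^{-1/6}$, like cubic Gauss sums \cite{patterson}. A main term of the same kind was recently established for the exponential sums of $x^3-3x$ over rational moduli \cite{ces}.
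\end{remark}

\begin{example}
Let $N=11$. There are two ideal classes, and we may take $\phi_f=3$ on the principal class and $\phi_f=-2$ on the other one. If $c$ is not a cube, the symbols in \eqref{eq t intro} add up to $0$, so $t_f(c)$ is $5$ times their sum over the principal ideals. Listing the solutions of $|x|^2+11|y|^2=3c$ in $\OO$ gives
\[
t_f(1)=3,\qquad t_f(10)=t_f(17)=t_f(19)=-15,\qquad t_f(26)=-30,\qquad t_f(35)=15.
\]
\end{example}

The functional equation forces the coefficients to be non-zero on many cube classes, unless they all vanish. This has the following consequence.

\begin{theorem}\label{theorem nonvanishing}
Let $f$ be as in Theorem~\ref{main theorem}. Suppose that $L(f,\chi_c,1)\neq0$ for one squarefree $c\equiv\pm1\pmod 9$ prime to $N$, where $c=1$ is allowed. Then, for every $\eps>0$ and large $x$,
\[
\#\{d\leq x \text{ cubefree}: L(f,\chi_d,1)\neq0\}\gg x^{1/12-\eps}.
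\]
If $\tr_{m,\phi_f}(\theta)\neq0$, the bound holds with $1/3$ in place of $1/12$. If $f$ belongs to an elliptic curve $E$, then $E(\Q(\sqrt[3]{d}))$ and $E(\Q)$ have the same rank for all these $d$.
\end{theorem}

\begin{remark}
The theorem needs no hypothesis on $f$ modulo $3$. Congruence arguments, like those of Kriz and Nordentoft \cite{kn} for Dirichlet twists, can give many more twists when they apply. In our family they need primes $p$ for which $a_p(f)-1-\eta(p)$ is a unit at a prime above $3$, and there are no such good primes if $E$ has a rational point of order $3$. Theorem~\ref{theorem nonvanishing} applies to such curves as well. An example is $X_0(14)$, for which $\phi_f$ takes the values $\pm1$, so that $t_f(1)\neq0$.
\end{remark}

The proofs of these two theorems have three steps.
\begin{enumerate}
\item We show by cubic reciprocity that the symbol $\cs{b}{c}$ of a hermitian form of cube determinant transforms under $\Gamma$ with Kubota's character. This gives the function $\psi$; see Theorem~\ref{theorem psi}.
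\item By unfolding, the Dirichlet series of the $t_f(c)$ becomes a finite sum of values of the cubic Eisenstein series at special points; see Theorem~\ref{theorem series}. The residue of that Eisenstein series is a multiple of $\theta$.
\item Following Hardy's argument in the circle problem \cite{hardy}, we deduce from the functional equation a lower bound for $\sum_{c\leq x}|t_f(c)|/c$. The Hecke relations show that one cube class contributes only $O(x^\eps)$ to this sum.
\end{enumerate}
Without the twist, the unfolding in step (2) is due to Elstrodt, Grunewald, and Mennicke \cite{egm87}. Traces over special points of $\HH^3$ twisted by a \emph{quadratic} character are used by Herrero, Imamo\=glu, von Pippich, and Schwagenscheidt \cite{hips}. Their character depends only on a residue class of $X$, whereas $\psi$ transforms with a character whose kernel is not a congruence subgroup.

For the constant function $\phi=1$ the twisted trace has a closed form.

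\begin{theorem}\label{theorem trace}
For every positive integer $n\equiv1\pmod 3$ we have
\[
\sum_{X\in\Gamma\backslash\QQ_{n^3}}\frac{\psi(X)}{|\Gamma_X|}\,\theta(P_X)=\frac{n^2}{2}\prod_{p\mid n}\left(1+\frac{\eta(p)}{p}\right).
\]
\end{theorem}

\begin{example}\label{example intro}
For $n=1$ there are two classes, and the theorem reads
\[
\theta(j)+2\omega\,\theta\left(\frac{3\omega+j}{2}\right)=1.
\]
The classes are determined in Section~\ref{section example}.
\end{example}

\begin{remark}
Two questions are not answered here. We cannot remove the assumption of one non-zero value from Theorem~\ref{theorem nonvanishing}, and we do not determine for which $f$ the trace $\tr_{m,\phi_f}(\theta)$ vanishes. The work of Ginzburg, Jiang, and Rallis \cite{gjr} on periods of cubic theta functions suggests a connection with central values of symmetric cube $L$-functions.
\end{remark}

Section~\ref{section preliminaries} collects what we need about cubic symbols and the cubic Eisenstein series. In Section~\ref{section psi} we construct $\psi$ and factor it into local symbols. Section~\ref{section traces} deals with an arbitrary $\Gamma$-invariant function $\phi$, and contains the functional equation and the proof of Theorem~\ref{theorem trace}. In Section~\ref{section L values} we take $\phi=\phi_f$ and prove Theorems~\ref{main theorem} and~\ref{theorem nonvanishing}.

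\section{Preliminaries}\label{section preliminaries}

We write $\Nm x=x\overline x$, and a subscript $p$ denotes completion at the rational prime $p$.

\subsection{Cubic symbols}

The cubic residue symbol $\cs{x}{y}$ is defined for $x,y\in\OO$ with $y$ prime to $3x$. It satisfies $\cs{-1}{y}=1$ and
\begin{equation}\label{eq reciprocity}
\cs{\overline x}{\overline y}=\cs{x}{y}^{-1},\qquad\text{and}\qquad \cs{x}{y}=\cs{y}{x}\ \text{ if } x,y\equiv\pm1 \!\!\pmod 3.
\end{equation}
For $x,y\in K_p^\times$ we let $[x,y]_p$ be the product of the cubic Hilbert symbols at the primes above $p$. We normalize them so that
\begin{equation}\label{eq tame}
[x,y]_p=\cs{x}{p}^{\ord_p(y)}\qquad(p\neq3,\ x\in\OO_p^\times,\ y\in\Q_p^\times).
\end{equation}
We have $\prod_p[x,y]_p=1$ for $x,y\in K^\times$. For $y\in\Q_p^\times$ we have $[\overline x,y]_p=[x,y]_p^{-1}$, so $[x,y]_p=1$ if also $x\in\Q_p^\times$. Now let $p\neq3$ and $y=p^{e}y_0$ with $y_0\in\Z_p^\times$ and $3\mid e$. The formula for the tame symbol gives
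\begin{equation}\label{eq tame cube}
[x,y]_p=\begin{cases}1,&\text{if $p$ is inert},\\ \varrho(y_0)^{\ord_p(x_1)-\ord_p(x_2)},&\text{if $p$ is split and } x=(x_1,x_2)\in\Q_p^\times\times\Q_p^\times,\end{cases}
\end{equation}
where $\varrho$ is a character of order $3$ of $\Z_p^\times$.

\subsection{Kubota's character}

We write elements of $\Gamma$ as $g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$, and put $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The stabilizer $\Gamma_\infty$ of $\infty$ consists of the matrices $\pm\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ with $t\in\oo$. The bottom rows of $\Gamma$ are the pairs in $\oo^2$ which are coprime in $\OO$.

By Kubota \cite{kubota66} and Patterson \cite{patterson}, there is a character $\kappa$ of $\Gamma$ which is trivial on $\SL_2(\Z)$ and on $\Gamma_\infty$, and which satisfies $\kappa(g)=\cs{\gamma}{\delta}$ for $g\equiv1\pmod 3$ with $\gamma\neq0$. (It is the complex conjugate of the character $\cs{\gamma}{\alpha}$.) Multiplying by elements of $\Gamma_\infty$ and by $S$, we find
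\begin{equation}\label{eq kappa}
\kappa(g)=\cs{\gamma}{\delta}\ \text{ if } 0\neq\gamma\in3\OO,\qquad \kappa(g)=\cs{\delta}{\gamma}\ \text{ if }\gamma\notin3\OO.
\end{equation}
Since $\kappa$ is invariant under right multiplication by $\Gamma_\infty$, it follows that
\begin{equation}\label{eq periodicity}
\cs{\gamma}{\delta+\gamma t}=\cs{\gamma}{\delta}\qquad(0\neq\gamma\in3\OO,\ \ \delta,t\in\oo,\ \ \delta\text{ prime to }\gamma).
\end{equation}

\subsection{The cubic Eisenstein series and the cubic theta function}

For $P=z+rj$ put $r(P)=r$. The cubic Eisenstein series
\[
E(P,s)=\sum_{g\in\Gamma_\infty\backslash\Gamma}\kappa(g)\,r(gP)^s\qquad(\Re(s)>2)
\]
satisfies $E(gP,s)=\kappa(g)^{-1}E(P,s)$. The following facts are due to Kubota \cite{kubota69} and Patterson \cite{patterson}. Since we need the exact constants, we derive them from the general theory of Eisenstein series \cite[Chapter~6]{egm98}, which applies to the kernel of $\kappa$.

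\begin{proposition}\label{proposition eisenstein}
\begin{enumerate}
\item The function $E^*(P,s)=\xi(3s-2)E(P,s)$ is holomorphic on $\C$ up to simple poles at $s=4/3$ and $s=2/3$. It decays exponentially in vertical strips, and $E^*(P,s)=E^*(P,2-s)$.
\item The only pole of $E(P,s)$ in $\Re(s)\geq1$ is at $s=4/3$, and $E(P,s)$ has polynomial growth in the strips $1+\eps\leq\Re(s)\leq3$.
\item The residue of $E(P,s)$ at $s=4/3$ is $\frac{4}{9L(\eta,2)}\theta(P)$, where $\theta$ has constant term $r^{2/3}$ at $\infty$ and vanishing constant terms at the other cusps of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The lattice $\oo$ has covolume $3\sqrt3/2$. Hence the constant term of $E$ at $\infty$ is $r^s+\Phi(s)r^{2-s}$ with
\[
\Phi(s)=\frac{2\pi}{3\sqrt3\,(s-1)}\sum_{0\neq\gamma\in\oo/\pm1}(\Nm\gamma)^{-s}\sum_{\substack{\delta\in\oo/\gamma\oo\\ (\gamma,\delta)=1}}\kappa\begin{pmatrix}*&*\\ \gamma&\delta\end{pmatrix}.
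\]
By \eqref{eq kappa} the inner sum is a character sum. It vanishes unless $\gamma$ is a cube, and then it equals $|(\OO/\gamma\OO)^\times|$. The non-zero cubes up to sign correspond to the non-zero ideals of $\OO$, so
\[
\Phi(s)=\frac{2\pi}{3\sqrt3\,(s-1)}\cdot\frac{\zeta_K(3s-3)}{\zeta_K(3s-2)}=\frac{\xi(3s-3)}{\xi(3s-2)}.
\]
This has absolute value $1$ on the line $\Re(s)=1$, where the scattering matrix is unitary. Hence the constant terms of $E$ at the other cusps vanish, and $E(P,s)=\Phi(s)E(P,2-s)$. In $\Re(s)\geq1$ the poles of $E$ are those of $\Phi$, so $s=4/3$ is the only one, and the residue of $\Phi$ there is $4/(9L(\eta,2))$. Since $\Phi(1)=-1$ we have $E(P,1)=0$, which cancels the pole of $\xi(3s-2)$ at $s=1$.

For $s=\sigma+it$ with $1<\sigma\leq3$ and $|t|\geq1$, the Maass--Selberg relation bounds the $L^2$-norm of $E$ on a compact set by $O((\sigma-1)^{-1/2})$. Elliptic regularity gives $E(P,s)\ll|t|^2(\sigma-1)^{-1/2}$, which completes (2). With Stirling's formula and the functional equation we get $E^*(P,s)\ll e^{-|t|}|\sigma-1|^{-1/2}$ in any vertical strip, for $|t|\geq1$. Averaging over discs of radius $1$ removes the last factor.
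\end{proof}

\section{A cubic twisting function on binary hermitian forms}\label{section psi}

In this section and the next one, $m$ is a positive cube prime to $3$. We abbreviate the elements of $\QQ_m$ by $X=[a,b,c]$.

\subsection{The transformation law}

If $c$ is prime to $3m$, then $\Nm b\equiv-m\pmod c$ shows that $b$ is prime to $c$, so that $\cs{b}{c}$ is defined.

\begin{theorem}\label{theorem psi}
There is a unique function $\psi:\QQ_m\to\{1,\omega,\omega^2\}$ such that $\psi(g.X)=\kappa(g)\psi(X)$ for all $g\in\Gamma$, and $\psi([a,b,c])=\cs{b}{c}$ whenever $c$ is prime to $3m$.
\end{theorem}

We begin with the generic case of the transformation law.

\begin{lemma}\label{lemma generic}
Let $g\equiv1\pmod 3$ and $g.[a,b,c]=[a',b',c']$. If $\gamma\neq0$ and $cc'$ is prime to $3m\gamma$, then $\cs{b'}{c'}=\kappa(g)\cs{b}{c}$.
\end{lemma}

\begin{proof}
Put $u=\gamma b+\delta c$. Multiplying out $gX\overline g^t$ gives
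\begin{equation}\label{eq identities}
cc'=u\overline u+m\gamma\overline\gamma,\qquad \gamma b'=\alpha c'-\overline u.
\end{equation}
The first identity shows that $u$ is prime to $cc'm\gamma\overline\gamma$. Moreover $u\equiv c\equiv\pm1\pmod 3$. We have $\gamma b\equiv u\pmod c$ and $\gamma b'\equiv-\overline u\pmod{c'}$, so by \eqref{eq reciprocity}
\[
\cs{b'}{c'}\cs{b}{c}^{-1}=\cs{u}{cc'}^{-1}\cs{\gamma}{cc'}^{-1}\cs{\gamma}{c}^{2}.
\]
As $m$ is a cube, reciprocity and \eqref{eq identities} give $\cs{u}{cc'}=\cs{cc'}{u}=\cs{\gamma}{u}\cs{\overline\gamma}{u}$. By \eqref{eq periodicity} with $t=m\overline\gamma$ we have $\cs{\gamma}{cc'}=\cs{\gamma}{u\overline u}=\cs{\gamma}{u}\cs{\overline\gamma}{u}^{-1}$. By \eqref{eq periodicity} with $t=b$ we have $\cs{\gamma}{u}=\cs{\gamma}{\delta c}$. Hence the right-hand side above equals $\cs{\gamma}{\delta}^{-2}=\kappa(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem psi}]
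Fix $X\in\QQ_m$. For rows $v,w\in\OO^2$ put $h(v,w)=vX\overline w^t$ and $h(v)=h(v,v)$. We call $v$ \emph{good} if it is the bottom row of some $g\in\Gamma$ and $h(v)$ is prime to $3m$. Good rows exist because $X$ is primitive. For a good row we write $g.X=[a',b',c']$, so that $c'=h(v)$, and we put
\[
F(v)=\kappa(g)^{-1}\cs{b'}{c'}.
\]
This does not depend on the choice of $g$. We show that $F$ is constant. Its value is then the only possible choice for $\psi(X)$, and it has both required properties.

We say that good rows $v\equiv w\pmod 3$ are \emph{linked} if $\det(v,w)$ is non-zero and prime to $h(v)h(w)$. Completing them to matrices which are congruent modulo $3$, we see from Lemma~\ref{lemma generic} that then $F(v)=F(w)$.

Let $v\equiv v'\pmod 3$ be any good rows. We look for a row $w\equiv v\pmod 3$ which is linked to both, and impose the following conditions at the primes $p\neq3$.
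\begin{enumerate}
\item If $p\mid m$, then $w\equiv v\pmod p$.
\item If $p\mid h(v)h(v')$, then $h(w)$, $\det(v,w)$, and $\det(v',w)$ are prime to $p$.
\item For all other $p$, no prime above $p$ divides one of the three vectors $w$, $(\det(v,w),h(v,w))$, and $(\det(v',w),h(v',w))$.
\end{enumerate}
Each condition has a solution modulo $p$. In (3) we can take $w\equiv v$, in view of
\[
h(v)h(w)=h(v,w)h(w,v)+m\,\Nm\det(v,w).
\]
In (2) the form $h$ is non-degenerate modulo $p$. If $p$ is inert, it has $p^2-p\geq2$ anisotropic lines, and at most one of them contains $v$ or $v'$. If $p$ is split, then $p\geq7$, and each of the two components of $w$ has to avoid at most three lines in $\F_p^2$.

The three vectors in (3) are injective $\Z$-linear functions of $w$. So (3) fails on a proportion $O(p^{-2})$ of the classes modulo $p$, and the number of $w\neq0$ in a ball of radius $T$ for which it fails at some $p>Y$ is $O(T^4/Y)$. Hence the set of $w$ satisfying all conditions has positive density. We take such a $w$ with both determinants non-zero. It is good. Suppose that a prime $\pp$ as in (3) divides $\det(v,w)$ and $h(w)$. Then $w$ is a unit multiple of $v$ modulo $\pp$, so $\pp\nmid h(w,v)$, and the displayed identity gives $\pp\mid h(v,w)$. This contradicts (3). The same argument applies to $v'$. Thus $w$ is linked to $v$ and $v'$, and $F(v)=F(v')$.

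Clearly $F(-v)=F(v)$. It remains to compare good rows $v,v'$ with $\det(v',v)\equiv1\pmod 3$. By strong approximation we may change them within their classes modulo $3$ so that they are still good and form the rows of some $g\in\Gamma$. Write $g.X=[a,b,c]$. Then $ac$ is prime to $3m$, and $Sg.X=[c,-\overline b,a]$. Therefore
\[
F(v)/F(v')=\cs{b}{ac}=\cs{b}{m+b\overline b}.
\]
If $3\nmid b$, this equals $\cs{m}{b}=1$ by reciprocity. If $3\mid b$ and $b\neq0$, it equals $\cs{b}{m}=1$ by \eqref{eq periodicity}. If $b=0$, then $ac=1$.
\end{proof}

\subsection{Local factors}

For $c\in\N$ let $\BB_c$ be the set of $b\in\oo/c\oo$ for which there is a form $[a,b,c]\in\QQ_m$. Then $\Gamma_\infty\backslash\QQ_m$ is the disjoint union of the sets $\BB_c$, and $\BB_c=\prod_{p^e\|c}\BB_{p^e}$.

We call a non-zero lift $b\in\oo_p$ of a class in $\BB_{p^e}$ \emph{exact} if $\ord_p(\Nm b+m)=e$. Exact lifts exist. Indeed, replacing $b$ by $b+ct$ replaces $a$ by $a+\overline bt+b\overline t+c\Nm t$, and by primitivity this is a unit for some $t\in\oo_p$.

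\begin{lemma}\label{lemma local}
For an exact lift $b$, the symbol $\psi_p(b)=[b,\Nm b+m]_p$ depends only on the class of $b$ in $\BB_{p^e}$. We have
\[
\psi([a,b,c])=\prod_{p\mid c}\psi_p(b).
\]
\end{lemma}

\begin{proof}
Choose exact lifts at all $p\mid 3mc$, allowing $e=0$, and approximate them closely by an element $b\in\oo$. Then $a$ is prime to $3mc$. By Theorem~\ref{theorem psi}, \eqref{eq tame}, and the product formula,
\[
\psi([a,b,c])=\psi([c,-\overline b,a])=\cs{b}{a}^{-1}=\prod_{p\mid a}[b,ac]_p^{-1}=\prod_{p\nmid a}[b,\Nm b+m]_p.
\]
Let $p\nmid3ac$. Either $b$ is a unit at $p$, or $\Nm b+m\equiv m\pmod p$ is a cube in $\Z_p^\times$. In both cases the factor at $p$ is $1$. So $\psi([a,b,c])=\prod_{p\mid3c}[b,\Nm b+m]_p$. The left-hand side does not depend on the lifts, and these can be varied one at a time, so each factor is independent of the lift. If $3\nmid c$, the exact lift $b=27$ shows that the factor at $3$ is $1$.
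\end{proof}

We will use the distribution of the norm on $p\OO_p$ for $p\neq3$. Give $\OO_p$ and $\Z_p$ volume $1$. For inert $p$ the norm has density $1+1/p$ at the $z\in\Z_p$ of positive even order, and density $0$ elsewhere. For split $p$ it has density $(1-1/p)(\ord_p(z)-1)$ at $z\in p\Z_p$. Here each of the values $1,\dots,\ord_p(z)-1$ of $\ord_p(b_1)$ contributes $1-1/p$.

It follows that $\BB_{p^e}$ contains $O(ep^e)$ classes divisible by $p$, since all their non-zero lifts are exact. There are no such classes for $p=3$. For every $p$ there are at most $2p^e$ other classes. Hence
\begin{equation}\label{eq count}
|\BB_c|\ll_\eps c^{1+\eps},\qquad\text{uniformly in } m.
\end{equation}

\section{Twisted traces of special values of the cubic theta function}\label{section traces}

\subsection{The twisted trace of the Eisenstein series as a Dirichlet series}

For a $\Gamma$-invariant function $\phi$ on $\QQ_m$ we put
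\begin{equation}\label{eq t general}
t_\phi(c)=\sum_{b\in\BB_c}\psi([a,b,c])\,\phi([a,b,c]),\qquad Z_\phi(s)=\sum_{c\geq1}t_\phi(c)c^{-s}.
\end{equation}
By \eqref{eq count} the series converges absolutely for $\Re(s)>2$.

\begin{theorem}\label{theorem series}
We have
\[
m^{s/2}Z_\phi(s)=\sum_{X\in\Gamma\backslash\QQ_m}\frac{\phi(X)\psi(X)}{|\Gamma_X|}E(P_X,s).
\]
In particular,
\begin{equation}\label{eq residue}
\operatorname*{Res}_{s=4/3}Z_\phi(s)=\frac{4\,\tr_{m,\phi}(\theta)}{9\,m^{2/3}L(\eta,2)},
\end{equation}
and parts (1) and (2) of Theorem~\ref{main theorem} hold with $\phi$ and $t_\phi$ in place of $\phi_f$ and $t_f$.
\end{theorem}

\begin{proof}
By Theorem~\ref{theorem psi} we have $\psi(X)E(P_X,s)=\sum_{g\in\Gamma_\infty\backslash\Gamma}\psi(g.X)\,r(P_{g.X})^s$. Each $\Gamma_\infty$-orbit in $\Gamma.X$ occurs $|\Gamma_X|$ times in this sum, and $r(P_{[a,b,c]})=\sqrt m/c$. This gives the identity. The continuation, the functional equation, and \eqref{eq residue} now follow from Proposition~\ref{proposition eisenstein}. For the asymptotic formula, we write the sum as $\frac{1}{2\pi i}\int_{(3)}Z_\phi(s)\widetilde W(s)x^sds$, with $\widetilde W$ the Mellin transform of $W$, and move the line of integration to $\Re(s)=1+\eps$.
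\end{proof}

\subsection{The trace for the constant function}

\begin{proof}[Proof of Theorem~\ref{theorem trace}]
Let $m=n^3$ and $\phi=1$. By Lemma~\ref{lemma local} the function $t(c)=t_\phi(c)$ is multiplicative. Since $-m$ is not a square modulo $3$, we have $t(3^e)=0$ for $e\geq1$. Let $p\neq3$. Multiplication by an element $u\in\OO_p$ of norm $1$ permutes $\BB_{p^e}$, and multiplies $\psi_p$ by $\cs{u}{p}^e$. The character $\cs{\cdot}{p}$ is non-trivial on these $u$. Hence $t(p^e)=0$ unless $3\mid e$.

For $p\nmid n$ and $l\geq1$ we have $t(p^{3l})=|\BB_{p^{3l}}|=p^{3l}(1-\eta(p)/p)$. So, away from $3n$, the series $Z_\phi(s)$ has the same Euler factors as $\zeta(3s-3)/L(\eta,3s-2)$.

Now let $p\mid n$, write $n=p^\nu n_0$ with $p\nmid n_0$, and let $l\geq1$. Classes $b\in\BB_{p^{3l}}$ which are not divisible by $p$ exist only for split $p$, and then there are $2(1-1/p)p^{3l}$ of them. One component of such a class is a unit, and we can choose an exact lift whose other component has order $3\min(l,\nu)$. So $\psi_p(b)=1$ by \eqref{eq tame cube}. The remaining classes contribute $p^{6l}I_l$ to $t(p^{3l})$, where
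\[
I_l=\int_{b\in p\OO_p,\ \ord_p(\Nm b+m)=3l}[b,\Nm b+m]_p\,db.
\]
We claim that
\begin{equation}\label{eq claim}
I_l=p^{-2l}V_l,\qquad V_l=\vol\{b\in p\OO_p:\ord_p(\Nm b+n)=l\}.
\end{equation}
In $I_l$ we substitute $\Nm b+m=p^{3l}y$, and in $V_l$ we substitute $\Nm b+n=p^ly$, with $y\in\Z_p^\times$. Put $\mu=\min(l,\nu)$. Then $\ord_p(\Nm b)$ equals $3\mu+\tau(y)$ in the first case and $\mu+\tau'(y)$ in the second. Here $\tau=\tau'=0$ if $l\neq\nu$, while $\tau(y)=\ord_p(y-n_0^3)$ and $\tau'(y)=\ord_p(y-n_0)$ if $l=\nu$. The functions $\tau$ and $\tau'$ have the same distribution.

For inert $p$ the symbol is $1$ and the density of the norm depends only on the parity of $\ord_p(\Nm b)$, so \eqref{eq claim} follows. For split $p$ we note that $\varrho(y)=1$ whenever $\tau(y)>0$. Hence \eqref{eq tame cube} gives
\[
p^{3l}I_l=\Big(1-\frac1p\Big)\int_{\Z_p^\times}\bigg(\sum_{i=1}^{3\mu-1}\varrho(y)^{2i}+\tau(y)\bigg)dy=\Big(1-\frac1p\Big)\int_{\Z_p^\times}\big(\mu-1+\tau'(y)\big)dy=p^lV_l.
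\]
This proves \eqref{eq claim}.

Since $\sum_{l\geq1}V_l=p^{-2}$, the Euler factor $\sum_{l\geq0}t(p^{3l})p^{-4l}$ at $s=4/3$ equals $1+p^{-2}$ for inert $p\mid n$, and $1+2p^{-1}+p^{-2}$ for split $p\mid n$. In both cases this is $1+\eta(p)/p$ times the generic factor $(1-\eta(p)p^{-2})/(1-p^{-1})$. Therefore
\[
\operatorname*{Res}_{s=4/3}Z_\phi(s)=\frac13\cdot\frac23\cdot\frac{1}{L(\eta,2)}\prod_{p\mid n}\left(1+\frac{\eta(p)}{p}\right),
\]
and the theorem follows from \eqref{eq residue}.
\end{proof}

\subsection{Example: the special points of determinant one}\label{section example}

We give the details for Example~\ref{example intro}. By reduction theory, every form in $\QQ_1$ is $g\overline g^t$ for some $g\in\SL_2(\OO)$. The stabilizer of the identity matrix in $\SL_2(\OO)$ is generated by $S$ and $D=\mathrm{diag}(\omega,\omega^2)$, and has order $12$. The cosets $\Gamma g$ correspond to the traceless matrices $A$ over $\F_3$, via $g\equiv1+\lambda A\pmod 3$, and $g\overline g^t\in\QQ_1$ if and only if $A$ is symmetric. On these nine matrices, $D$ acts by shifting the diagonal and $S$ acts by $A\mapsto-A$. So there are two orbits, of sizes $3$ and $6$, which give two classes with $|\Gamma_X|=2$ and $|\Gamma_X|=1$.

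The first class is that of $[1,0,1]$. The only rows in $\oo^2$ on which this form takes the value $2$ are $(\pm1,\pm1)$, so each form $[a,b,2]$ in its class has $b\equiv1\pmod 2$. Hence $[5,3\omega,2]$ represents the second class, and $\psi([5,3\omega,2])=\cs{3\omega}{2}=\omega$. Theorem~\ref{theorem trace} now gives the stated identity.

\begin{remark}
The first terms of Patterson's Fourier expansion give $\theta(j)\approx1.307$. To this precision, the value agrees with $\frac13+\frac{\Gamma(1/3)^3}{2\pi^2}$. We have no proof that the two numbers are equal.
\end{remark}

\subsection{A lower bound for the coefficients}

\begin{proposition}\label{proposition lower bound}
If $t_\phi$ is not identically zero, then $\sum_{c\leq x}|t_\phi(c)|/c\gg x^{1/12-\eps}$ for large $x$.
\end{proposition}

\begin{proof}
In the variable $w=3s-2$ we can write
\[
m^{s/2}\xi(3s-2)Z_\phi(s)=\Gamma(w)\sum_{\nu>0}A(\nu)\nu^{-w},
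\]
where $A(\nu)$ is the sum of $m^{1/3}t_\phi(c)c^{-2/3}$ over all $c\in\N$ and all non-zero ideals $\mathfrak a\subseteq\OO$ with
\[
\nu=\frac{2\pi}{\sqrt3}\,m^{-1/6}c^{1/3}\,\Nm\mathfrak a.
\]
These $\nu$ form a discrete set, and $A(\nu_1)\neq0$ for some $\nu_1>0$. Summing over $\mathfrak a$ first, and using \eqref{eq count}, we find
\begin{equation}\label{eq A bound}
\sum_{0<\nu\leq Y}|A(\nu)|\ll Y\sum_{c\leq\sqrt m\,Y^3}\frac{|t_\phi(c)|}{c}\ll Y^{4+\eps}.
\end{equation}
Let $A(0)$ be the residue of the completed series at $w=2$, and put $G(y)=\sum_{\nu\geq0}A(\nu)e^{-\nu y}$. The completed series is invariant under $w\mapsto2-w$ and decays in vertical strips. By Mellin inversion, $G(1/y)=y^2G(y)$.

For $z>0$ we compute $\int_0^\infty G(y)e^{-z^2/y}y^{-7/2}dy$ term by term, once directly and once after the substitution $y\mapsto1/y$. This gives
\[
\sqrt\pi\sum_{\nu\geq0}A(\nu)e^{-2z\sqrt\nu}\left(\frac{\nu}{z^3}+\frac{3\sqrt\nu}{2z^4}+\frac{3}{4z^5}\right)=\Gamma\Big(\frac92\Big)\sum_{\nu\geq0}\frac{A(\nu)}{(z^2+\nu)^{9/2}}.
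\]
By \eqref{eq A bound} both sides converge absolutely and are holomorphic for $\Re(z)>0$, so the identity holds there. Take $z=\sigma+i\sqrt{\nu_1}$ and let $\sigma\to0^+$. On the right, the term $\nu=\nu_1$ has size $\asymp\sigma^{-9/2}$ and the sum of the others stays bounded. On the left, the terms with $\nu>Y=\sigma^{-2-\eps}$ contribute $O(1)$. Hence $\sum_{0<\nu\leq Y}|A(\nu)|\gg Y^{5/4-2\eps}$ for all large $Y$. The claim follows from the first inequality in \eqref{eq A bound}.
\end{proof}

\section{Square roots of central $L$-values}\label{section L values}

We return to the newform $f$ and to the notation \eqref{eq order}.

\subsection{Special points and ideal classes}

The algebra $B$ is ramified at $\infty$ and at the inert primes which divide $N$ to an odd power. The order $\OO+\OO J/k$ has reduced discriminant $3N$. The element $\lambda^{-1}(k+J/k)$ has trace $0$ and integral norm $(k^2+N)/3$, and it follows that $R$ is an order which contains $\OO+\OO J/k$ with index $3$. So $R$ has reduced discriminant $N$. The existence and uniqueness of $\phi_f$ follow from the Jacquet--Langlands correspondence and \cite{gross88}; see also \cite[Section~1]{cst}.

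To $X=[a,b,c]\in\QQ_m$ we attach the lattice
\[
I_X=\OO c+\OO(b+J)=(\OO+\OO P_X)c,
\]
which is a left ideal of the order $\OO+\OO J\subseteq R$. Since $gP=(\alpha P+\beta)(\gamma P+\delta)^{-1}$, we have $I_{g.X}\in I_XB^\times$ for $g\in\Gamma$. For each $p$ we can move $X$ to a form with $p\nmid c$. So $I_X$ is locally principal, and its reduced norm is $c$. Thus $\phi_f(X)=\phi_f(RI_X)$ is a well-defined $\Gamma$-invariant function on $\QQ_m$.

We define $t_f=t_{\phi_f}$ by \eqref{eq t general}. For $c$ prime to $3N$ this agrees with \eqref{eq t intro}. Parts (1) and (2) of Theorem~\ref{main theorem} are now contained in Theorem~\ref{theorem series}.

\subsection{The coefficients as toric periods}

A hat denotes tensor product with $\widehat\Z$. Let $T=\widehat K^\times/K^\times\widehat\Q^\times$. For a left $R$-ideal $I$ and $u\in\widehat K^\times$ we write $Iu=B\cap\widehat Iu$. We use two known results.

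First, by Waldspurger \cite{wal85}, if $\chi$ is a character of $T$ and $\int_T\chi(u)\phi_f(Iu^{-1})du\neq0$ for some $I$, then $L(f,\chi,1)\neq0$. Secondly, we need the formula of Gross \cite{gross87} in the form given by Cai, Shu, and Tian \cite[Section~1]{cst}. Let $c$ be prime to $N$, put $\OO(c)=\Z+c\OO$, and suppose that the right order of $I$ meets $K$ in $\OO(c)$. If $\chi$ is a ring class character of conductor exactly $c$, then
\begin{equation}\label{eq cst}
\bigg|\sum_{\mathfrak a\in\mathrm{Pic}(\OO(c))}\chi(\mathfrak a)\phi_f(I\mathfrak a^{-1})\bigg|^2=C\,[\OO(c)^\times:\Z^\times]^2\,c\,L(f,\chi,1),
\end{equation}
where $C>0$ depends only on $f$ and $\phi_f$.

As a character of $T$, we normalize $\chi_d$ by $\chi_d(u)=\prod_p[u_p,d]_p$.

\begin{proposition}\label{proposition period}
If $t_f(c)\neq0$, then $L(f,\chi_{3^ic},1)\neq0$ for some $i\in\{0,1,2\}$. Moreover, \eqref{eq gross} holds for squarefree $c\equiv\pm1\pmod 9$ prime to $N$.
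\end{proposition}

\begin{proof}
Since $K$ has class number $1$ and $\widehat\OO^\times=\langle\omega\rangle\times\widehat\oo^\times$, we have $T=\widehat\oo^\times/\widehat\Z^\times$. This group acts on $\BB_c$ by $b\mapsto b\overline u/u$. From $Ju=\overline uJ$ we get
\[
(b+J)u^{-1}=\overline u^{-1}(b\overline u/u+J),
\]
so the action replaces $RI_X$ by $RI_Xu^{-1}$. By Lemma~\ref{lemma local} it multiplies $\psi$ by
\[
\chi(u)=\prod_{p\mid c}[\overline u_p/u_p,\Nm b_p+m]_p=\prod_{p\mid c}[u_p,\Nm b_p+m]_p,
\]
where the $b_p$ are exact lifts of $b$. Thus the contribution of the orbit of $b$ to $t_f(c)$ is a multiple of $\int_T\chi(u)\phi_f(RI_Xu^{-1})du$. By \eqref{eq tame} the characters $\chi$ and $\chi_c$ agree on $\OO_p^\times$ for all $p\neq3$. So $\chi/\chi_c$ is a character of order dividing $3$ of $\oo_3^\times/\Z_3^\times\cong\Z_3$, that is, a power of $\chi_3$. The first claim now follows from Waldspurger's theorem.

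Now let $c$ be as in the second claim. Then $c$ is a cube in $\Q_3$, so $\chi=\chi_c$, and this character has conductor $c$. By Hilbert's Theorem~90 the group $(\OO/c\OO)^\times/(\Z/c\Z)^\times$ acts simply transitively on $\BB_c$, and the right order of $RI_X$ meets $K$ in $\OO(c)$. For $c>1$ this group maps onto $\mathrm{Pic}(\OO(c))$ with kernel of order $3$, and $\OO(c)^\times=\Z^\times$. For $c=1$ it is trivial and $[\OO^\times:\Z^\times]=3$. In both cases \eqref{eq cst} gives \eqref{eq gross} with $C_f=9C$.
\end{proof}

\subsection{Non-vanishing of central $L$-values}

\begin{lemma}\label{lemma hecke}
Write $c=c_0c_1$, where $c_1$ is the largest divisor of $c$ prime to $3N$, and let $q$ be the product of the primes dividing $c_1$. Then $t_f(c)\ll c^{1+\eps}(q/c_1)^{1/2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma local} and \eqref{eq tame}, the function $\psi$ is constant on the fibres of $\BB_c\to\BB_{c_0}\times\BB_q$. We bound the sum of $\phi_f$ over one fibre.

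Let $p^e\|c_1$, so that $R_p\cong M_2(\Z_p)$. For $b\in\BB_{p^e}$ the ideals $\OO_pp^i+\OO_p(b+J)$ with $0\leq i\leq e$ form a path $v_0,\dots,v_e$ without backtracking in the Bruhat--Tits tree. Fixing $b$ modulo $p$ fixes $v_1$. The $p^{e-1}$ lifts of this class give distinct vertices $v_e$, hence they give all endpoints of such paths starting with $v_0,v_1$. Let $F$ be a function on the tree with eigenvalue $a_p(f)$, and let $S_e$ be its sum over these endpoints. Then $S_1=F(v_1)$, $S_2=a_p(f)F(v_1)-F(v_0)$, and $S_{e+1}=a_p(f)S_e-pS_{e-1}$ for $e\geq2$. Hence
\[
S_e=a_{p^{e-1}}(f)F(v_1)-a_{p^{e-2}}(f)F(v_0),
\]
where the last term is omitted for $e=1$. By the Eichler--Shimura bound, $|S_e|\leq2e\,p^{(e-1)/2}\sup|F|$.

We apply this at each prime dividing $c_1$ in turn, which is possible because the operators at different primes commute. So the sum over a fibre is $\ll c^\eps(c_1/q)^{1/2}$. By \eqref{eq count} there are $\ll(c_0q)^{1+\eps}$ fibres.
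\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem nonvanishing}]
Write each $c\leq x$ as $c=c_0d_1l^3$, with $c_0$ as in Lemma~\ref{lemma hecke} and $d_1$ cubefree. Then $q/c_1\leq l^{-2}$, so $|t_f(c)|/c\ll x^\eps/l$. There are only $O(x^\eps)$ possible values of $c_0$. Hence the $c$ with a given $d_1$ contribute $O(x^{3\eps})$ to $\sum_{c\leq x}|t_f(c)|/c$.

By \eqref{eq gross} and the hypothesis, $t_f$ is not identically zero. So the whole sum is $\gg x^{1/12-\eps}$ by Proposition~\ref{proposition lower bound}. If $\tr_{m,\phi_f}(\theta)\neq0$, it is $\gg x^{1/3}$ by Theorem~\ref{main theorem}(2). Thus the $c\leq x$ with $t_f(c)\neq0$ give $\gg x^{1/12-4\eps}$, respectively $\gg x^{1/3-3\eps}$, different values of $d_1$. For each of them, Proposition~\ref{proposition period} provides a cubefree $d\leq9x$ whose part prime to $3N$ is $d_1$ and which satisfies $L(f,\chi_d,1)\neq0$. This proves the lower bounds.

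Finally, let $f$ belong to $E$. Since $3\nmid N$, the curve has no complex multiplication by $K$, which is the only quadratic subfield of $K(\sqrt[3]{d})$. In this situation, Nekov\'a\v r \cite{nekovar} proved that $L(f,\chi_d,1)\neq0$ implies the vanishing of the $\chi_d$-part of $E(K(\sqrt[3]{d}))\otimes\C$. This gives the statement on ranks.
\end{proof}

\subsection{Non-vanishing of the twisted trace}

\begin{proof}[Proof of Theorem~\ref{main theorem}(3)]
Take $N=m=n^3$ and $k=1$ in \eqref{eq order}. All implied constants in this proof are independent of $n$. By Proposition~\ref{proposition eisenstein}(3), the function $\theta(P)$ differs by $O(1)$ from the sum of $\kappa(g)r(gP)^{2/3}$ over those $g\in\Gamma_\infty\backslash\Gamma$ with $r(gP)>1$. Unfolding as in Theorem~\ref{theorem series}, we obtain
\begin{equation}\label{eq truncated}
\tr_{m,\phi}(\theta)=n\sum_{c<\sqrt m}t_\phi(c)c^{-2/3}+O\bigg(\sum_{X\in\Gamma\backslash\QQ_m}|\phi(X)|\bigg).
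\end{equation}
Each $\SL_2(\OO)$-class of forms has a member with $c\ll\sqrt m$, and \eqref{eq count} also holds with $\OO$ in place of $\oo$. So $|\Gamma\backslash\QQ_m|\ll m^{1+\eps}$, and \eqref{eq truncated} gives $\tr_{m,1}(\theta)\ll m^{1+\eps}$.

Let $\phi_0$ be the characteristic function of the class of principal $R$-ideals, and suppose that $RI_X=Ry$. Then $I_Xy^{-1}$ is an $\OO$-submodule of index $3$ in $R$, and $P_X=e_1e_2^{-1}$ for a basis $e_1,e_2$ of it. There are $O(1)$ such submodules, and the bases of each form six orbits under $\SL_2(\OO)$. So $\phi_0$ is supported on $O(1)$ classes in $\Gamma\backslash\QQ_m$.

The element $y$ has reduced norm $c$, and the elements of $R$ outside $K$ have reduced norm at least $m/3$. If $c<\sqrt m$ and $n$ is large, it follows that $y\in\OO$. Comparing the coefficients of $J$ in $b+J\in Ry$ then shows that $y\mid\lambda$, so $c\in\{1,3\}$. By \eqref{eq truncated},
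\[
\tr_{m,\phi_0}(\theta)=n\big(1+3^{-2/3}t_{\phi_0}(3)\big)+O(1).
\]
Here $t_{\phi_0}(3)$ lies in a fixed finite subset of $\OO$, and $3^{2/3}\notin K$. Hence $|\tr_{m,\phi_0}(\theta)|\gg n$.

The mass of $R$ is $n^2(n-1)/12$. So the projection of $\phi_0$ to the constant functions is $O(1/m)$, and contributes $O(m^\eps)$ to the trace. For large $n$ there is therefore a Hecke eigenfunction $\phi$ orthogonal to the constants with $\tr_{m,\phi}(\theta)\neq0$. As the reduced norm maps $\widehat R^\times$ onto $\widehat\Z^\times$, this function corresponds to a newform $f$ of weight $2$, whose level is a power of $n$.

Let $\mathfrak P$ be the maximal ideal of the maximal order of the division algebra $B_n$. Then $R_n^\times=\OO_n^\times(1+\mathfrak P^2)$, so the level of $f$ divides $n^3$. If it equals $n^3$, then $\phi=\phi_f$. Otherwise the local representation is trivial on $1+\mathfrak P$, and $\phi$ is invariant under $\OO_n^\times(1+\mathfrak P)$, which is the full unit group. Then $f$ has level $n$, and $\phi$ is the pullback of $\phi_f$ from the maximal order containing $R$. That order is given by \eqref{eq order} with $N=k=n$, so again $\phi=\phi_f$ as functions on $\QQ_m$.
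\end{proof}

\end{document}
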